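\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\p}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\hA}{\widehat{\mathcal A}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sT}{\mathsf T}
\newcommand{\sZ}{\mathsf Z}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Real rank zero, unique traces and stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

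\begin{abstract}
We construct a simple, separable, unital, nuclear, quasidiagonal C$^*$-algebra with real rank zero, a unique trace and weakly unperforated $K_0$-group which does not have stable rank one. It has the Elliott invariant of a nuclear algebra of tracial rank zero. Hence Elliott's conjecture fails for stably finite algebras of real rank zero.
\end{abstract}

\maketitle

\section{Introduction}

Lin's classification theorem \cite{lin:classify} made it important to recognize tracial rank zero from abstract hypotheses. N.~Brown \cite{brown} showed that, even with a unique trace, the known necessary conditions do not suffice. His example is not exact, and what goes wrong is visible in its von Neumann algebra. It therefore left the nuclear world untouched.

In that world there are strong positive results. Matui and Sato \cite[Section 6]{MS} proved that a simple, separable, unital, nuclear, quasidiagonal algebra with a unique trace, real rank zero and strict comparison has tracial rank zero. Strict comparison is now known to imply $\cZ$-stability for all simple, separable, non-elementary nuclear algebras (see \cite{regular}), and a recent preprint of Lin \cite{lin:etr} announces that quasidiagonality can be dropped. The counterexamples to Elliott's conjecture due to R{\o}rdam \cite{rordam:acta} and Toms \cite{toms} do not have real rank zero.

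These positive results need comparison \emph{in the algebra}, whereas the Elliott invariant only records comparison \emph{in $K_0$}. For a simple algebra of real rank zero, the bridge between the two is stable rank one. It is an old problem whether simple, stably finite algebras of real rank zero always have stable rank one (see \cite{STW}). If this were so for nuclear algebras, then weak unperforation of $K_0$ could replace strict comparison in the theorem of Matui and Sato. We show that it is not so.

\begin{thm}\label{thm:main}
There is a simple, separable, unital, \emph{nuclear} C$^*$-algebra $A$ such that:
\begin{enumerate}
\item[$\bullet$] $A$ has real rank zero and a unique tracial state $\tau$;
\item[$\bullet$] $A$ is the closure of an increasing union of residually finite dimensional subalgebras, so it is quasidiagonal and stably finite;
\item[$\bullet$] $K_0(A)^+=\{0\}\cup\{x:\tau(x)>0\}$, and $K_0(A)$ is weakly unperforated with Riesz interpolation;
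\item[$\bullet$] there are projections $p,q\in A$ with $[p]\le[q]$ in $K_0(A)$ but $p\not\precsim q$.
\end{enumerate}
Thus $A$ does not have cancellation of projections, stable rank one or tracial rank zero.
\end{thm}

\begin{cor}
There are two simple, separable, unital, nuclear, stably finite C$^*$-algebras of real rank zero which have the same Elliott invariant and are not isomorphic. One of them has tracial rank zero.
\end{cor}

\begin{proof}
Take $A$ and $A\otimes\cZ$. Their invariants agree because $K_0(A)$ is weakly unperforated \cite{GJS}. The second has stable rank one and real rank zero \cite[Sections 6 and 7]{rordam:Z}, and tracial rank zero by \cite{MS}.
\end{proof}

The inclusion $A\subset A\otimes\cZ$ is a $KK$-equivalence, so this failure has nothing to do with the UCT. We say nothing about Elliott's conjecture when stable rank one is assumed as well as real rank zero. Likewise, Brown's question about exact algebras assumes stable rank one. Our point is that this assumption cannot be replaced by information about $K_0$.

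The shape of our inductive limit comes from \cite{dadarlat,brown}. Twisting point evaluations by line bundles, so as to protect an Euler class, is Villadsen's idea \cite{villadsen}. Playing an Euler class against operators of finite propagation goes back to \cite{rordam:acta} (see also \cite{BR}), and a nonzero index obstructs stable rank one in the non-simple examples of \cite{LR}. The link between cutting a band matrix and almost commuting matrices appears in \cite{hastings}.

The main new ingredient is a C$^*$-algebra of continuous families of \emph{quasiseparable} matrices, that is, matrices whose off-diagonal corners have bounded rank. Such matrices, with their realizations and Cholesky factors, are familiar in systems theory \cite{DV,EG}. We prove that, modulo operators of bounded rank, the families form a nuclear algebra of real rank zero and stable rank one, however large the dimensions of the parameter spaces. Euler classes survive perturbations of this kind.

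Section \ref{sec:properties} states that result and builds $A$ from it. Section \ref{sec:works} verifies the properties of $A$. Section \ref{sec:details} supplies the missing proof.

\section{The Construction: What It Needs}\label{sec:properties}

\subsection*{Data and notation}

Let $X$ be compact Hausdorff and let $K$ be a continuous matrix-valued function on $X$. We say $K$ has \emph{size} at most $r$ if there is a continuous matrix-valued function $\alpha$ with $r$ rows such that
$$\ker\alpha(x)\subset\ker K(x)\qquad(x\in X).$$
Size dominates rank and is subadditive. It does not increase when $K$ is multiplied on either side by a continuous function. It is also invariant under adjoints, as one sees by using $\alpha K^*$.

A \emph{chain} is a pair $(X,N)$ with $N\in\mathbb N$. We call $1,\dots,N$ its \emph{sites}, write $\delta_a$ for the basis vectors of $H=\C^N$, and write $Q_s$ for the projection onto the first $s$ of them. The \emph{width} of $T\in C(X,M_N)$ is the largest of the sizes of the commutators $[T,Q_s]$. Width is subadditive for sums and products, and is preserved by adjoints and inverses.

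Let $\cF=(X_i,N_i)_{i\in I}$ be any family of chains. A \emph{section} is an element of $\prod_iC(X_i,M_{N_i})$. The word ``bounded'' always means uniformly in $i$ and $x$. Inside $\prod_i\prod_{x\in X_i}M_{N_i}$ we consider:
\begin{enumerate}
\item[$\bullet$] $\cA=\cA(\cF)$, the closure of the sections of bounded width;
\item[$\bullet$] $\cJ$, the closure of the sections of bounded size, an ideal in $\cA$;
\item[$\bullet$] $\cK$, the closure of all elements of bounded rank, \emph{continuous or not}, an ideal in the whole product.
\end{enumerate}
Put $\hA=\cA+\cK$. We order the basis of $\C^N\otimes\C^n$ by sites first. This identifies $M_n(\cA)$ and $M_n(\hA)$ with the algebras of the family $(X_i,nN_i)$.

\begin{thm}\label{thm:data}
For every family of chains, $\cA\cap\cK=\cJ$, and $\hA$ is nuclear, with real rank zero and stable rank one.
\end{thm}

Next we spread these algebras over trees. A \emph{stage} consists of chains $(X_i,N_i)$, finite rooted trees $\sT_i$ and subsets $\sZ_i\subset\sT_i$, for $i\in\mathbb N$. The degrees of the vertices must be bounded, and every vertex of $\sZ_i$ must be at distance at least $i$ from the root. Consider bounded families $T=(T_i(x))_{i,\,x\in X_i}$ of operators on $\ell^2(\sT_i)\otimes\C^{N_i}$, with entries $T_{vw}\colon X_i\to M_{N_i}$. We call $T$ \emph{controlled} if for some $R$:
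\begin{enumerate}
\item[$\bullet$] $T_{vw}=0$ when $d(v,w)>R$;
\item[$\bullet$] $\rank[T_{vw}(x),Q_s]\le R$ for all $v,w,x,s$;
\item[$\bullet$] if $d(v,\sZ_i)>R$, then $T_{vw}$ is the sum of a continuous function of norm and width at most $R$ and an arbitrary function of rank at most $R$.
\end{enumerate}
The controlled families form a unital $*$-algebra, whose closure we call $\cC$. Evaluation at the points $x$ shows that $\cC$ is residually finite dimensional.

Suppose some of the vertices are grouped into disjoint blocks of bounded diameter. The closure of the controlled families which are supported on these vertices and are block diagonal will be called a \emph{block algebra}.

\begin{lem}\label{lem:block}
Block algebras are nuclear, with real rank zero and stable rank one.
\end{lem}

\begin{proof}
Form a family $\cF_R$ as follows. A block $b\subset\sT_i$ contributes the chain $(X_i,|b|N_i)$ if $d(b,\sZ_i)>R$. Otherwise it contributes all the chains $(\{x\},|b|N_i)$ with $x\in X_i$. The numbers $|b|$ are bounded, so the block algebra is the closure of the increasing union of the algebras $\hA(\cF_R)$. Apply Theorem \ref{thm:data}.
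\end{proof}

\subsection*{The inductive system}

We define stages with algebras $\cC_k$, projections $e_k\in\cC_k$, and separable nuclear subalgebras $B_k\subset C_k:=e_k\cC_ke_k$ containing $e_k$. At the first stage $X_i$ is a point, $N_i=i$, $\sT_i$ consists of its root, and $\sZ_i=\emptyset$. We take $e_1=1$ and $B_1=\C e_1$.

Given stage $k$, choose a unital representation $\sigma_k\colon B_k\to M_n$, with $n=n_k>k$. Attach a new path of length $i$ to every vertex of $\sT_i$, and call the result $\sT_i'$. Let $\sZ_i'$ consist of $\sZ_i$ and the tips of the new paths. Put
$$X_i'=X_i\times(\C P^{n})^{\sT_i'\times\{1,\dots,N_i\}}.$$
Let $\cC_k'$ be the algebra of the stage $(X_i',N_i,\sT_i',\sZ_i')$. Pulling back and extending by zero embeds $\cC_k$ in $\cC_k'$. Let $\Lambda_k\in M_{n+1}(\cC_k')$ be the projection which is diagonal in vertices and sites, and whose entry at $(v,a)$ is the tautological rank one projection on the factor $\C P^n$ indexed by $(v,a)$.

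Stage $k+1$ is obtained from this one by multiplying $N_i$ by $1+n(n+1)$. Thus $\cC_{k+1}=M_{1+n(n+1)}(\cC_k')$. For $b\in\cC_k$ write $b^\circ=b\oplus0\in\cC_{k+1}$, and define
$$\p_k(b)=b\oplus\big(\sigma_k(b)\otimes\Lambda_k\big)\quad(b\in B_k),\qquad e_{k+1}=\p_k(e_k).$$
Each $e_k$ is diagonal in the vertices.

Put $f_k=0\oplus(e_{11}\otimes\Lambda_k)$. The columns $v_0,\dots,v_n$ of $\Lambda_k$ satisfy $\sum v_l^*v_l=1$ and $\sum v_lv_l^*=\Lambda_k$. Hence $f_k$ and $e_{k+1}$ are full in $\cC_{k+1}$. Moreover the $v_le_k$ give elements $w_l\in C_{k+1}$ with
\begin{equation}\label{eq:w}
\sum_lw_l^*w_l=e_k^\circ,\qquad\sum_lw_lw_l^*\le f_k .
\end{equation}

We make our choices so that the following hold.
\begin{enumerate}
\item For $b\in B_j$, we have $\|\sigma_k(\p_{k-1}\cdots\p_j(b))\|\to\|b\|$ as $k\to\infty$.
\item $B_{k+1}$ contains $B_k^\circ$, $0\oplus(M_{n_k}\otimes\Lambda_k)$ and the $w_l$.
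\item For self-adjoint $g\in B_k$, the distance from $\p_k(g)$ to the invertible self-adjoint elements is the same in $B_{k+1}$ as in $C_{k+1}$.
\item If $k\ge2$ and $[\p_k(f_{k-1})]-[\p_k(e_{k-1}^\circ)]$ is positive in $K_0(C_{k+1})$, then it is positive in $K_0(B_{k+1})$.
\end{enumerate}
Condition (1) is met by a diagonal argument, since the $B_k$ are separable and residually finite dimensional and the $\p_k$ are injective. Conditions (2)--(4) only ask that $B_{k+1}$ contain a certain countable set. Every countable subset of a nuclear algebra lies in a separable nuclear subalgebra, so the next lemma completes the construction.

For $L\in\mathbb N$ define a function on vertices by
\begin{equation}\label{eq:omega}
\omega(v)=\cos\big(\pi\,d(v,\mathrm{root})/L\big).
\end{equation}
Let $L>2R$. Divide each of the sets $\{\omega\ge-\frac12\}$, $\{\omega\le\frac12\}$ and $\{|\omega|\le\frac12\}$ into blocks, two vertices being in the same block if they are joined within the set by steps of length at most $R$. The vertices of a block have a common ancestor within distance $2L+R$, so the diameters are bounded. Call the three resulting block algebras $\cD_+$, $\cD_-$ and $\cD_0$. Note that $\cD_0\subset\cD_+\cap\cD_-$.

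\begin{lem}
The algebra $\cC$ of any stage is nuclear.
\end{lem}

\begin{proof}
Take Lipschitz functions $\rho_\pm$ of $\omega$, supported in $\{\pm\omega\ge-\frac12\}$, with $\rho_+^2+\rho_-^2=1$. Let $E_\pm\colon\cC\to\cD_\pm$ be the block diagonal compressions. The completely positive contraction $T\mapsto\sum_\pm\rho_\pm E_\pm(T)\rho_\pm$ factors through the nuclear algebra $\cD_+\oplus\cD_-$. If $T$ is controlled with constant $R$, its image is $\sum_\pm\rho_\pm T\rho_\pm$, which tends to $T$ as $L\to\infty$.
\end{proof}

\section{Why this is enough}\label{sec:works}

Let $A=\varinjlim(B_k,\p_k)$. It is unital, separable and nuclear, and the $B_k$ form a dense nest of residually finite dimensional subalgebras. In this section, $b\in B_k$ is identified with $\p_k(b)$, and not with $b^\circ$.

\subsection*{Simplicity}

A nonzero ideal contains a nonzero $b\in\bigcup B_k$, and $\sigma_k(b)\ne0$ for large $k$ by (1). By (2) the ideal contains $0\oplus(M_{n_k}\otimes\Lambda_k)$. By \eqref{eq:w} it also contains $e_k^\circ$, and hence the unit.

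\subsection*{Unique trace}

Each $B_k$ has a tracial state, so $A$ has one. If $\tau$ is any tracial state on $A$, then \eqref{eq:w} gives $\tau(e_k^\circ)\le\tau(f_k)\le1/n_k$. For $b\in B_k$ we have $\tau(b)=\tau(b^\circ)+\tau(1-e_k^\circ)\tr\sigma_k(b)$, where $\tr$ is the normalized trace. Therefore
\begin{equation}\label{eq:trace}
\tau(b)=\lim_k\tr\sigma_k(b)\qquad\big(b\in\textstyle\bigcup B_j\big),
\end{equation}
which determines $\tau$.

\subsection*{Real rank zero}

We use a theorem of Kachkovskiy and Safarov \cite[Theorem 1.1]{KS}. There is an absolute constant $C$ such that, in any unital C$^*$-algebra $D$ of real rank zero, the distance from $z\in D$ to the normal elements with finite spectrum is at most
\begin{equation}\label{eq:KS}
C\Big(\|[z,z^*]\|^{1/2}+\sup_{\lambda\in\C}\dist\big(z-\lambda,GL_0(D)\big)\Big).
\end{equation}

Here is how we control the second term. Suppose $D$ has stable rank one, $f\in D$ is a full projection, and $yf=fy=0$. Then
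\begin{equation}\label{eq:GL0}
y\in\overline{GL_0(D)}.
\end{equation}
Indeed, approximate $y$ by an invertible $y'\in(1-f)D(1-f)$. In stable rank one, $GL/GL_0=K_1$ \cite[Theorem 2.10]{rieffel}, and $K_1(fDf)\cong K_1(D)$. So there is a unitary $u\in fDf$ with $y'+\e u\in GL_0(D)$ for all $\e>0$.

\begin{lem}\label{lem:cut}
Let $g\in B_k$ be a self-adjoint contraction such that the spectrum of $\sigma_k(g)$ is $\eta$-dense in $[-1,1]$. Then $\p_k(g)$ is within $O(\eta)$ of an invertible self-adjoint element of $C_{k+1}$, with an absolute implied constant.
\end{lem}

\begin{proof}
Write $e=e_{k+1}$. Take a controlled self-adjoint contraction $g_1\in C_k$ within $\eta$ of $g$. Put $g_0=g_1\oplus(\sigma_k(g)\otimes\Lambda_k)$, and let $R\geq1$ be a control constant for it. Form $\omega,\cD_0,\cD_\pm$ at stage $k+1$, with $L$ very large. Let $z\in e\cD_0e$ be the compression of $\omega e+ig_0$ to $\{|\omega|\le\frac12\}$. Then $\|[z,z^*]\|=O(1/L)$.

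Split $e\cD_0e$ into finitely many direct summands $D$, according to the set of values which $\omega$ takes on a block. Such a set is $(\pi/L)$-dense in its convex hull $I$. Let $\lambda\in\C$. If $\lambda\notin I+i[-1,1]$, then $\lambda$ is outside the closed numerical range of $z$ in $D$, so $z-\lambda\in GL_0(D)$.

Otherwise, choose a value $\omega_0$ within $\pi/L$ of $\operatorname{Re}\lambda$, and a nonzero eigenprojection $q_0$ of $\sigma_k(g)$ whose eigenvalue $\mu$ is within $\eta$ of $\operatorname{Im}\lambda$. Let $f\in D$ be the restriction of $q_0\otimes\Lambda_k$ to the vertices where $\omega=\omega_0$. Every block of $D$ contains such a vertex, so $f$ is full in $D$. It annihilates $z-\omega_0-i\mu$ on both sides. By \eqref{eq:GL0}, $\dist(z-\lambda,GL_0(D))\le\eta+\pi/L$.

For large $L$, \eqref{eq:KS} now gives a normal element $\omega'+ig'\in e\cD_0e$ with finite spectrum within $O(\eta)$ of $z$. Let $P_+$ and $P_-$ be the spectral projections of $\omega'$ in $e\cD_0e$ for $(0,\infty)$ and $(-\infty,0]$. They commute with $g'$, so $\|P_-g_0P_+\|=O(\eta)$. The usual estimate for spectral projections of separated half-lines gives
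$$\|P_-1_{\{\omega\ge1/3\}}\|=O(\eta),\qquad\|P_+1_{\{\omega\le-1/3\}}\|=O(\eta).$$
Put $E_\pm=P_\pm+e1_{\{\pm\omega>1/2\}}\in\cD_\pm$, so that $E_++E_-=e$. For large $L$, $g_0$ only connects $\{\pm\omega>\frac12\}$ to $\{\pm\omega\ge\frac13\}$. It follows that $\|E_-g_0E_+\|=O(\eta)$. Finally, $E_\pm g_0E_\pm$ lies in $E_\pm\cD_\pm E_\pm$, which has real rank zero by Lemma \ref{lem:block}.
\end{proof}

\begin{prop}
$A$ has real rank zero.
\end{prop}

\begin{proof}
Let $h\in\bigcup B_k$ be self-adjoint and let $\e>0$. If the spectrum of $h$ omits a point of $[-\e,\e]$, subtract that point. Otherwise put $m=\max(|h|,\e)$ and $g=hm^{-1}$. The spectrum of $g$ is $[-1,1]$, and by (1) the spectra of the $\sigma_k(g)$ become dense in it. By Lemma \ref{lem:cut} and (3), $g$ is a limit of invertible self-adjoint elements of $A$. Hence so is $h=m^{1/2}gm^{1/2}$.
\end{proof}

\subsection*{The order on $K_0$}

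This is what the new paths are for.

\begin{lem}\label{lem:push}
$[e_k^\circ]\le[f_k]$ in $K_0(A)$.
\end{lem}

\begin{proof}
Let $\theta=1\oplus0\in\cC_{k+1}$, so that $e_k^\circ\le\theta$. Let $P$ be $\theta$ or $f_k$. It is diagonal in the vertices, and its entries are continuous and of bounded width. For $0\le j\le i$, let $P^{(j)}$ be obtained by moving the entry of $P$ at each vertex $j$ steps along the path attached to it at the next stage. The shift along these paths is controlled, and gives
$$\sum_{j<i}P^{(j)}\sim\sum_{j>0}P^{(j)}\quad\text{in }\cC_{k+1}'.$$
So $P$ has the same $K_0$-class as its copy $(P^{(i)})_i$ at the tips.

At each vertex, both $\theta$ and $f_k$ are direct sums of rank one projections, one for each consecutive group of $1+n_k(n_k+1)$ sites. No continuity is required at the tips, so their copies there are equivalent. Thus $[\theta^\circ]=[f_k^\circ]$ in $K_0(\cC_{k+2})$.

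By \eqref{eq:w}, the integer $r=\rank\sigma_{k+1}(f_k)-\rank\sigma_{k+1}(e_k^\circ)$ is nonnegative. Hence
$$[\p_{k+1}(f_k)]-[\p_{k+1}(e_k^\circ)]=[(\theta-e_k^\circ)^\circ]+r[f_{k+1}]\ge0$$
in $K_0(\cC_{k+2})$. The same is true in the full corner $C_{k+2}$, and (4) applies.
\end{proof}

Now let $x\in K_0(A)$ with $\tau(x)>0$. Write $x=[p]-[q]$ with $p,q\in M_m(B_j)$. For $k\ge j$ put $r_k=\rank\sigma_k(p)-\rank\sigma_k(q)$. Regarding $p$ and $q$ as matrices over $B_k$, we get
$$x=[p^\circ]-[q^\circ]+r_k[f_k]\ge r_k[f_k]-m[e_k^\circ]\ge(r_k-m)[f_k].$$
By \eqref{eq:trace}, $r_k/n_k\to\tau(x)$, and so $x\ge0$. Since $\tau$ is faithful, $K_0(A)^+$ is as stated in Theorem \ref{thm:main}. Weak unperforation follows at once. So does Riesz interpolation, because $0<\tau(f_k)\to0$ makes $\tau(K_0(A))$ dense in $\R$.

\subsection*{Failure of cancellation}

Let $p=e_1^\circ$ and $q=1-p$ in $B_2$. As $f_1\le q$, Lemma \ref{lem:push} gives $[p]\le[q]$.

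\begin{prop}
$p\not\precsim q$ in $A$.
\end{prop}

\begin{proof}
Otherwise $p\precsim q$ in some $B_k$. In $\cC_k$, the image of $p$ dominates the original copy $\theta$ of $e_1$. This is a constant projection of rank $i$, sitting at the root of $\sT_i$.

The image of $q$ is diagonal in the vertices, with continuous entries of bounded width. It defines a vector bundle $G_i$ over $X_i$. The space $X_i$ is a product of projective spaces $\C P^{n_l}$, and $G_i$ is a direct sum to which each factor contributes at most $n_l$ copies of its tautological line bundle. So the top Chern class of $G_i$ is nonzero.

Since $\theta\precsim q$, there is a controlled $w=qw\theta$ with $w^*w\ge\frac45\theta$. For all large $i$, the nonzero entries of $w$ are near the root and far from $\sZ_i$. Discard the other $i$. Then $w=w'+w''$, where $w''$ has bounded rank, and $w'=qw'\theta$ has boundedly many nonzero entries, all continuous and of bounded width. Thus, for the family $(X_i,N_i)$,
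$$b=(\tfrac12\theta-w'^*w')_+\in\cA\cap\cK=\cJ.$$

Choose a section $b'$ of size at most $r$ with $\|b-b'\|<\frac12$, and let $\alpha$ witness its size. If $0\ne\xi=\theta\xi$ and $w'(x)\xi=0$, then $b(x)\xi=\frac12\xi$. Hence $b'(x)\xi\neq0$, and so $\alpha(x)\xi\ne0$. Therefore $(w',\alpha)$ embeds the trivial bundle of rank $i$ into $G_i\oplus\C^r$. For $i>r$ the complement has smaller rank than $G_i$ and the same Chern classes. So the top Chern class of $G_i$ vanishes, a contradiction.
\end{proof}

Theorem \ref{thm:main} is now reduced to Theorem \ref{thm:data}.

\section{How to get the data}\label{sec:details}

Fix a family of chains. We suppress the index $i$, and no constant below depends on $i$ or on $x$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the suprema of the pointwise, unnormalized, trace and Hilbert--Schmidt norms. Put $\chi(\lambda)=\min(1,\max(0,\lambda))$.

\subsection*{Small operators}

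Two facts about size are used repeatedly.
\begin{enumerate}
\item[(S1)] Let $f\colon X\to\R$ be continuous. If $K$ has size at most $r$ on each set $\{|f-c|\le1\}$, $c\in\Z$, then $K$ has size at most $2r$.
\item[(S2)] If $\ker\alpha\subset\ker K$ pointwise, put $\gamma=\alpha^*(\alpha\alpha^*+\e)^{-1/2}$. Then $\gamma$ is a continuous contraction, and $K\gamma\gamma^*\to K$ uniformly on $X$ as $\e\to0$.
\end{enumerate}
For (S1), multiply the local witnesses by $(1-|f-c|)_+$, and add them separately over even and odd $c$. Fact (S2) is Dini's theorem for $K(1-\gamma\gamma^*)K^*$.

For continuous $u\colon X\to\R$, let $Q_u$ be the diagonal matrix with entries $\chi(u-a+1)$. This agrees with the old notation when $u$ is an integer. By (S1), $Q_u-Q_u^2$ has bounded size, and so does $[T,Q_u]$ if $T$ has bounded width. Thus $Q_u$ is a central projection modulo $\cJ$.

\begin{lem}\label{lem:HS}
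If $T\in\cA$ and $\|T\|_2<\infty$, then $T\in\cJ$. Moreover $\cA\cap\cK=\cJ$, and $\cJ$ is nuclear.
\end{lem}

\begin{proof}
The function $F(u)=\Tr(Q_uT^*T)+u/N$ is strictly increasing on $[0,N]$. Fix $m$, and define continuous $u_0,\dots,u_m$ by $F(u_j)=jF(N)/m$. Put $d_j=(Q_{u_j-1}-Q_{u_{j-1}+1})_+$. By (S1), $d_j\equiv Q_{u_j}-Q_{u_{j-1}}$ modulo $\cJ$, so $T\equiv\sum_jd_jTd_j$. The $d_j$ have disjoint supports and $\|Td_j\|_2^2\le(\|T\|_2^2+1)/m$. Letting $m\to\infty$ gives $T\in\cJ$.

If $0\le T\in\cA\cap\cK$, then $(T-\e)_+$ has bounded rank and hence lies in $\cJ$. Finally, $\cJ$ is the closure of the directed union of the subhomogeneous algebras $\overline{K\cA K}$, with $K\ge0$ of bounded size.
\end{proof}

The next estimate is a relative of the classical bound for a transfer function by the trace norm of its Hankel operator.

\begin{lem}\label{lem:tri}
Let $T$ be a matrix which is strictly block lower triangular with respect to projections $0=P_0\le\dots\le P_m=1$. Then
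$$\|T\|\le2\pi\max_s\|P_s^\perp TP_s\|_1.$$
\end{lem}

\begin{proof}
Let $\xi,\eta$ be unit vectors with block components $\xi_a,\eta_a$. Divide $[0,2]$ into consecutive intervals $I_a$ of lengths $m_a=\|\xi_a\|^2+\|\eta_a\|^2$, discarding those of length zero. Let $x_a$ be the midpoint of $I_a$. Then
$$\langle T\xi,\eta\rangle=\int_0^2\Tr(TK_u^*)\,du,\qquad K_u=\sum_{x_a<u<x_b}\frac{\eta_b\xi_a^*}{x_b-x_a}.$$
By convexity,
$$\frac{\|\eta_b\|\|\xi_a\|}{x_b-x_a}\le(m_am_b)^{-1/2}\int_{I_a}\int_{I_b}\frac{dy\,dx}{y-x}.$$
So Hilbert's inequality gives $\|K_u\|\le\pi$. Each $K_u$ lies in a single corner $P_s^\perp(\cdot)P_s$, and the result follows.
\end{proof}

Let $\Delta(T)$ be the strictly lower triangular part of $T$ plus half its diagonal. This map is bounded for each of the Banach algebra norms
$$\|T\|'=\|T\|+\sup_s\|[T,Q_s]\|_1,\qquad\|T\|''=\sum_{k\in\Z}(1+|k|)^5\sup_a\|T_{a+k,a}\|;$$
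for the first, use Lemma \ref{lem:tri}. If $E=E^*$ is small in one of these norms, the equation $Y=\Delta(E-Y^*Y)$ has a small solution by the contraction principle. Thus
\begin{equation}\label{eq:chol}
1+E=(1+Y)^*(1+Y),
\end{equation}
with $Y$ lower triangular and small in the same norm. The same holds with the factors in the other order.

\subsection*{Clocks}

A section of bounded width can act at many length scales, and these vary with the site and with $x$. We keep track of them as follows.

A \emph{clock} $t$ assigns to each chain continuous real functions $t_1\le\dots\le t_N$ with bounded increments. A section $T$ has \emph{$t$-propagation} at most $R$ if $T_{ab}(x)=0$ whenever $|t_a(x)-t_b(x)|>R$. Let $\cA_t$ be the closure of the sections of bounded width and finite $t$-propagation. Let $\cJ_t$ be the closure of those among them for which
\begin{equation}\label{eq:localHS}
\sup_{x,\ c\in\R}\ \sum_{|t_a(x)-c|\le1}\|T(x)\delta_a\|^2<\infty .
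\end{equation}
Then $\cJ_t$ is an ideal in $\cA_t$. For the zero clock, $\cJ_0=\cJ$ by Lemma \ref{lem:HS}. For the \emph{standard clock} $t_a=a$, the algebra $\cJ_t=\cA_t$ is the closure of the band matrices, and contains $1$.

Write $t\preceq s$ if $t_b-t_a\le C(1+s_b-s_a)$ for all $a<b$. In this case $\cA_s\subset\cA_t$, so $\cA_s$ multiplies $\cJ_t$ into itself. It follows by induction that for clocks $t^1\succeq\dots\succeq t^m$ the sum
\begin{equation}\label{eq:layers}
\cJ_{t^1}+\dots+\cJ_{t^m}
\end{equation}
is a C$^*$-algebra. It is an iterated extension of quotients of the $\cJ_{t^j}$, and $\cA_{t^1}$ multiplies it into itself.

Neither $\cA_t$ nor $\cJ_t$ changes if we rescale $t$, add a function of $x$ to it, or add $a/N$ to $t_a$. So, when convenient, we assume that $t$ is strictly increasing, and extend it to a piecewise linear homeomorphism of $\R$ with bounded slopes and $t(0)=0$.

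Applying (S1) to the function $t_s$ and the commutator with $Q_s$ gives a third fact.
\begin{enumerate}
\item[(S3)] If $T_c$, $c\in\Z$, have bounded norms and widths, and $T_c$ is supported on the sites with $|t_a-c|\le R$, then $\sum_cT_c$ has bounded norm and width.
\end{enumerate}

Fix a Lipschitz function $\phi\geq0$ supported in $[-1,1]$ with $\sum_{c\in\Z}\phi(\cdot-c)^2=1$. For $L\ge1$ let $\phi_c$ be the diagonal matrix $\phi(t/L-c)$, and put $\Pi_L(T)=\sum_c\phi_cT\phi_c$. By (S3), $\Pi_L$ maps $\cA$ into $\cA_t$. For a matrix of $t$-propagation at most $R$,
\begin{equation}\label{eq:pinch}
\|T-\Pi_L(T)\|\le C\|T\|R/L.
\end{equation}
Indeed, $\Pi_L(T)$ is the average of $fTf$ over all $f=\sum\pm\phi_c$, and these are $O(1/L)$-Lipschitz functions of $t$.

\begin{lem}\label{lem:Jt}
$\cJ_t$ is nuclear.
\end{lem}

\begin{proof}
Let $\psi_c=\chi(2-|t/L-c|)$. By Lemma \ref{lem:HS}, $T\mapsto(\psi_cT\psi_c)_c$ maps $\cJ_t$ into the nuclear algebra $\cJ(\cF\times\Z)$. By (S3), $(K_c)_c\mapsto\sum\phi_cK_c\phi_c$ maps this algebra back into $\cJ_t$. Both maps are completely positive contractions. Their composition is $\Pi_L$, which tends to the identity by \eqref{eq:pinch}.
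\end{proof}

Here is a way to make clocks. Suppose that for $a<b$ we have continuous functions $\mu(a,b)$ with values in $[0,1]$, which increase with the interval $[a,b]$. Put
$$t_b=\max\Big\{\sum_j\mu(a_j,b_j):a_1<b_1\le a_2<b_2\le\dots\le b\Big\},$$
the empty sum being allowed. The increments of $t$ are at most $1$, and $t_b-t_a\ge\mu(a,b)$. Also, $t_b-t_a$ exceeds by at most $1$ the maximum formed from intervals inside $[a,b]$. In particular, $t_b-t_a\le1$ if $\mu(a,b)=0$.

Given clocks $s$ and $t$, let $s\wedge t$ be the clock made from $\mu(a,b)=\min(1,s_b-s_a,t_b-t_a)$. Then $s\wedge t\preceq s,t\preceq s+t$.

\begin{lem}\label{lem:sort}
$\cJ_s+\cJ_t\subset\cJ_{s+t}+\cJ_{s\wedge t}$.
\end{lem}

\begin{proof}
Let $T$ have bounded width and $t$-propagation at most $R$, and satisfy \eqref{eq:localHS}. Take $L=1$. Then $T\phi_c^2$ is supported where $\psi_c(a):=\chi(R+2-|t_a-c|)$ equals $1$. Put
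$$\lambda_c=\max_{a,b}\psi_c(a)\psi_c(b)(s_b-s_a),\qquad T''=T\sum_c\chi(\lambda_c-1)\phi_c^2.$$
Then $T-T''$ has $s$-propagation at most $2$, so it lies in $\cJ_{s+t}$.

It remains to check \eqref{eq:localHS} for $T''$ and $s\wedge t$. It suffices to bound the sum over an interval $[a,b]$ on which $s\wedge t$ varies by less than $1$. Then $t_b-t_a<1$ or $s_b-s_a<1$, and the first case is clear. In the second, suppose that $\lambda_c>1$ and $\phi_c$ does not vanish on $[a,b]$. The support of $\psi_c$ is an interval which meets $[a,b]$ and is not contained in it, so it contains $a$ or $b$. This leaves boundedly many $c$, and each $\|T\phi_c^2\|_2$ is bounded.
\end{proof}

\subsection*{Nuclearity}

\begin{prop}\label{prop:layers}
Every finite subset of $\cA$ is approximately contained in an algebra \eqref{eq:layers} in which $t^1$ is the standard clock and $t^m=0$. In particular, $\cA$ is nuclear.
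\end{prop}

\begin{proof}
Lemma \ref{lem:sort} lets us insert a clock $s$ into a decreasing list $t^1\succeq t^2\succeq\cdots$: replace $t^1$ by $s+t^1$, and go on to insert $s\wedge t^1$ into the rest. So it suffices to show that the closed span $\mathcal L$ of all the $\cJ_t$ is $\cA$. Nuclearity then follows from Lemma \ref{lem:Jt}.

By Lemma \ref{lem:tri}, we need only consider a strictly lower triangular section $T$ of bounded width. We use induction on a bound $k$ for the \emph{ranks} of its corners $Q_s^\perp TQ_s$. If $k=0$, then $T=0$.

Fix $\delta>0$, and put $\nu(a,b)=\|Q_{b-1}^\perp TQ_a\|$. Let $t'$ be the clock made from $\mu=\chi(2-\nu/\delta)$, and put $t_a=2t_a'+a/N$. The increments of $t$ are at most $3$, and for $a<b$,
\begin{equation}\label{eq:nu}
t_b-t_a\le1\ \Rightarrow\ \nu(a,b)>\delta,\qquad t_b-t_a>3\ \Rightarrow\ \nu(a,b)<2\delta.
\end{equation}
For integers $c\ge0$ put $u_c=\min(t^{-1}(c),N)$ and $d_c=Q_{u_{c+1}}-Q_{u_c}$. The $d_c$ add up to $1$, and $d_c$ is supported where $c<t_a<c+4$. We have $T=\sum_{c'\ge c}d_{c'}Td_c$.

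\emph{Distant terms are small.} Let $T_{\rm far}$ be the sum of the terms with $c'\ge c+7$. By \eqref{eq:nu}, each operator $(1-Q_{u_{c+7}})TQ_{u_{c+1}}$ has norm at most $2\delta$ and rank at most $k$. Consider $Q_s^\perp T_{\rm far}Q_s$. The terms with $u_c\ge s$ contribute nothing. Those with $u_{c+7}\le s$ add up to a compression of one such operator. At most seven values of $c$ remain. So the trace norm is at most $16k\delta$, and Lemma \ref{lem:tri} gives $\|T_{\rm far}\|\le32\pi k\delta$.

\emph{Nearby terms lie in $\cJ_t$.} Put $d_c'=(Q_{u_{c+1}-3}-Q_{u_c+2})_+$. The operators $d_{c'}Td_c$ with $c<c'<c+7$ have bounded rank, and so do the operators $d_cTd_c-d_c'Td_c'$. By (S3), their sum lies in $\cJ_t$.

\emph{On what is left, the rank can be lowered.} The function $d_c'$ vanishes wherever $u_{c+1}-u_c\le5$. On $X_c=\{u_{c+1}-u_c\ge5\}$ consider
$$K_c=(1-Q_{u_{c+1}-2})TQ_{u_c+1}=(1-Q_{u_{c+1}-2})[T,Q_{u_c+1}].$$
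Its size is at most some constant $r$, and its norm exceeds $\delta$ at every point by \eqref{eq:nu}. By (S2) there are continuous vectors $\gamma_1,\dots,\gamma_r$ of norm at most $1$ such that the open sets $\{\|K_c\gamma_j\|>\delta/2r\}$ cover $X_c$. Let $(\rho_{c,j})_j$ be a subordinate partition of unity. On the $j$th set put
$$\xi=Q_{u_c+1}\gamma_j,\qquad\eta=(1-Q_{u_{c+1}-2})K_c\gamma_j,$$
so that $\eta^*T\xi=\|K_c\gamma_j\|^2$. Let $F_{c,j}$ be the strictly lower triangular part of $T\xi\eta^*T/(\eta^*T\xi)$. It has bounded width and bounded Hilbert--Schmidt norm. So $\sum_{c,j}\rho_{c,j}d_c'F_{c,j}d_c'\in\cJ_t$, by (S3).

We are left with the $r$ sections
$$T_j=\sum_c\rho_{c,j}\,d_c'(T-F_{c,j})d_c'.$$
They are strictly lower triangular, and have bounded width by (S3). At each point, the summands live on disjoint intervals. Suppose the cut after site $s$ divides the support of $d_c'$. Then $\xi\in Q_sH$ and $\eta\in Q_s^\perp H$. With $\Gamma=Q_s^\perp TQ_s$ we get
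$$Q_s^\perp(T-F_{c,j})Q_s=\Gamma-\frac{\Gamma\xi\eta^*\Gamma}{\eta^*\Gamma\xi}.$$
This vanishes on $\ker\Gamma$ and on $\xi$, so it has rank at most $k-1$. By induction $T_j\in\mathcal L$. Hence $\dist(T,\mathcal L)\le32\pi k\delta$, and $\delta$ was arbitrary.
\end{proof}

\subsection*{Stable rank one}

The unitaries we need are long products of reflections. The first lemma will tell us that they belong to $\cA$.

\begin{lem}\label{lem:causal}
Let $U$ be a unitary section with $\|U\|'<\infty$ and $\|U_{a,a+k}\|=O(k^{-4})$ for $k>0$. Suppose that for each $\e>0$, all the $[U,Q_s]$ are within $\e$ of functions of bounded size. Then $U\in\cA$.
\end{lem}

\begin{proof}
Let $T$ be obtained from $U$ by deleting the entries more than $k$ places above the diagonal. Then $\|U-T\|'\le C\sum_{j>k}j^{-3}$, so $\|TT^*-1\|'$ is small for large $k$. By \eqref{eq:chol}, $TT^*=LL^*$ with $L$ lower triangular and close to $1$. So $U_0=L^{-1}T$ is a unitary close to $U$, and $Q_sU_0Q_{s+k}^\perp=0$.

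It follows that $P_s=Q_{s+k}-U_0^*Q_sU_0$ is a projection. It is close to $Q_{s+k}-U^*Q_sU$, and hence at distance less than $1$ from a function $K_s$ of bounded size. Then $\ker K_sP_s=\ker P_s$, so $P_s$ has bounded size. Therefore $U_0$ has bounded width.
\end{proof}

\begin{lem}\label{lem:band}
Let $z$ be a section of band matrices of bounded bandwidth, and let $t$ be any clock. Then $z\oplus1$ is a limit of elements $G+G'$, where $G\in M_2(\cA_t)$ is invertible modulo $M_2(\cJ)$ and $G'\in M_2(\cJ_t)$.
\end{lem}

\begin{proof}
Fix $\e>0$. Choose a smooth $\vartheta\colon[0,\infty)\to[0,\pi/2]$ which vanishes near $0$ and equals $\pi/2$ on $[\e,\infty)$. Put
$$v=z|z|^{-1}\sin\vartheta(|z|),\quad\kappa=\cos\vartheta(|z^*|),\quad W=\begin{pmatrix}v&\kappa\\-\cos\vartheta(|z|)&v^*\end{pmatrix}.$$
Then $W$ is unitary. Its entries are built from smooth functions of band matrices, so by polynomial approximation they decay away from the diagonal faster than any power. Put $z_0=(|z|-\e)_+$ and $z_1=vz_0$. Then
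$$\|z-z_1\|\le\e,\qquad W(z_0\oplus0)=z_1\oplus0,\qquad\kappa z_1=0.$$
Our aim is to move the second column of $W$ back to the second summand without disturbing $\ker\kappa\oplus0$.

\emph{Making the column triangular.} Let $S\delta_a=\delta_{a+1}$, $S\delta_N=0$, which is unitary modulo $\cJ$. Take $n$ large, and let $H_0$ be the span of the $\delta_b$ with $b\le N-2n$. Let $v'$ be $v^*$ with its entries at distance at least $n$ from the diagonal deleted. The column $y'=(\kappa,S^nv')\colon H_0\to H\oplus H$ satisfies $\|y'^*y'-1\|''\to0$ as $n\to\infty$.

By \eqref{eq:chol}, multiplying $y'$ on the right by a lower triangular matrix close to $1$ produces an isometry $y$. We fix $n$ so that $y$ is within $\e$ of $(\kappa,S^nv^*)|_{H_0}$. The first component of $y\delta_b$ lies in the range of $\kappa$, and the second is supported on sites $a>b$. The part of $y\delta_b$ at distance more than $k$ from $b$ has norm $O(k^{-5})$.

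\emph{The reflections.} Put $\delta_b'=(0,\delta_b)$, and consider the unit vectors $w_b=(y\delta_b-\delta_b')/\sqrt2$. We have
\begin{equation}\label{eq:orth}
w_a\perp y\delta_b\quad(a<b),\qquad w_a\perp\delta_b'\quad(a>b).
\end{equation}
Let $u_c=t^{-1}(c)$ for $c\in\Z$, and let $\ell_b$ be the distance from $b$ to $\{u_c:c\in\Z\}$. For a large constant $D$, put
$$U_b=1+\big(e^{i\pi\chi(\ell_b-D)}-1\big)w_bw_b^*,\qquad U=U_{N-2n}\cdots U_2U_1.$$
If $\ell_b\ge D+1$, then $U_b$ exchanges $y\delta_b$ and $\delta_b'$. So \eqref{eq:orth} gives
\begin{equation}\label{eq:swap}
Uy\delta_b=\delta_b'\qquad(\ell_b\ge D+1,\ b\le N-2n).
\end{equation}
Also, $U$ is the identity on $\ker\kappa\oplus0$.

\emph{$U$ is close to $M_2(\cA_t)$.} The following constants do not depend on $D$. We have
$$[U,Q_s]=\sum_bU_{N-2n}\cdots U_{b+1}[U_b,Q_s]U_{b-1}\cdots U_1.$$
The $b$th term has size at most $2$ and trace norm $O((1+|b-s|)^{-5})$. So $\|U\|'<\infty$, and the commutators are uniformly approximable by functions of bounded size.

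Next write $U=U_>U_\le$ by splitting the product at site $m$. Summing the tails of the $w_b$ shows that $(U_\le-1)Q_{m+k}^\perp$ and $Q_{m-k}(U_>-1)$ have norm $O(k^{-4})$. Hence so does $Q_{m-k}UQ_{m+k}^\perp$. Lemma \ref{lem:causal} now gives $U\in M_2(\cA)$.

As $U_b=1$ when $\ell_b\le D$, we have $\|[U,Q_s]\|_1=O(D^{-4})$ at the cuts $s=\lfloor u_c(x)\rfloor$. By Lemma \ref{lem:tri}, each $U(x)$ is within $O(D^{-4})$ of its block diagonal part for these cuts. That part has $t$-propagation at most $1$. By \eqref{eq:pinch}, $\Pi_L(U)\in M_2(\cA_t)$ is as close to $U$ as we please when $D$ and $L$ are large.

\emph{Conclusion.} The element $G_0=\Pi_L(U)(1\oplus S^n)W\in M_2(\cA_t)$ is invertible modulo $M_2(\cJ)$. Let $d$ be the diagonal matrix with entries $\chi(D+2-\ell_b)$ for $b\le N-2n$, and $1$ for the other $b$. Then $d\in\cJ_t$, since $t$ has bounded slopes. By \eqref{eq:swap}, $G_0(z_0\oplus(1-d))$ is within $O(\e)$ of $z_1\oplus(1-d)$. So $G=G_0((z_0+\e)\oplus1)$ is within $O(\e)$ of $z\oplus1$ modulo $M_2(\cJ_t)$.
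\end{proof}

\begin{prop}\label{prop:sr1}
$\cA/\cJ$ has stable rank one.
\end{prop}

\begin{proof}
Call $z\in\cA$ \emph{good} if its image in $\cA/\cJ$ is a limit of invertibles. Products and limits of good elements are good. If $z\oplus1$ is good, then so is $z$, by taking Schur complements. Thus we may pass to matrix algebras, or add sites to the ends of the chains.

We show by induction on $m$, for all families at once, that if $t^1\succeq\dots\succeq t^m=0$, then every element of $1+\cJ_{t^1}+\dots+\cJ_{t^m}$ is good. This suffices, by Proposition \ref{prop:layers}. The case $m=1$ is trivial. For the inductive step write $s=t^1$, $t=t^2$, $\mathcal I=\cJ_{t^2}+\dots+\cJ_{t^m}$ and
$$z=1+y+y',\qquad y\in\cJ_s,\quad y'\in\mathcal I.$$
We may assume that $y$ has bounded width and finite $s$-propagation, and satisfies \eqref{eq:localHS}. We may also assume that $s(0)=0$ and that the increments of $s$ lie in $(0,\frac12]$. Add $2N+2$ sites, on which $s$ has increments $\frac12$ and the other clocks are constant. Extend $y$ and $y'$ by zero.

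We first turn $y$ into a band matrix. Let $\phi_c=\phi(s-c)$ for $0\le c\le N$. By Lemma \ref{lem:HS} for $\cF\times\Z$, and (S2), there are a constant $r$ and continuous contractions $\gamma_c\colon\C^r\to H$ for which all the $y\phi_c(1-\gamma_c\gamma_c^*)$ are uniformly small. Put
$$\Xi=(\phi_c\gamma_c)_c\colon E=\bigoplus_{c=0}^N\C^r\to H.$$
The supports of the $y\phi_c$ have bounded overlap, so $y\Xi\Xi^*$ is as close to $y$ as we please. Moreover $\Xi^*y\Xi$ has bounded bandwidth on the chain $E$.

Next we place $E$ along the original chain. Let $u_c=s^{-1}(c)$, so that $u_{c+1}-u_c\ge2$. The unit vectors
$$v_c=\sum_a(Q_{u_c+1}-Q_{u_c})_{aa}^{1/2}\,\delta_a$$
are continuous and have disjoint supports. They define an isometry $V\colon E\to H\otimes\C^r$. Where $|s_a-c|\le1$, the operators $Q_aV$ and $VQ^E_c$ differ in boundedly many fixed columns; here $Q_c^E$ projects onto the summands up to $c$. So, by (S1), $T\mapsto VTV^*$ preserves bounded width. Give $E$ the clock $c\mapsto t(u_c)$, whose increments are bounded since $t\preceq s$. Then this map carries the algebras $\cA_t$, $\cJ_t$ and $\cJ$ of $E$ into those of $H\otimes\C^r$.

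By (S3), the entries of $y\Xi V^*$ and $V\Xi^*$ lie in $\cA_s\subset\cA_t$. For any $a$ and $b$, the matrices $(1+ab)\oplus1$ and $1\oplus(1+ba)$ differ by elementary row and column operations with entries $\pm a,\pm b$. So, up to invertible factors over $\cA_t$, we may replace $(1+y\Xi\Xi^*)\oplus1$ by $1\oplus(1+V\Xi^*y\Xi V^*)$.

Now apply Lemma \ref{lem:band} to $1+\Xi^*y\Xi$. In a suitable matrix algebra, it shows that $(1+y)\oplus1$ is close to $G+G'$, where $G$ is a matrix over $\cA_t$ which is invertible modulo $\cJ$, and $G'$ is a matrix over $\cJ_t$. The inverse of $G$ modulo $\cJ$ can be taken over $\cA_t$, and $\cA_t\mathcal I\subset\mathcal I$. Hence, modulo $\cJ$, $z\oplus1$ is close to $G(1+y'')$ for a matrix $y''$ over $\mathcal I$. The latter element is good by induction. The error can be made arbitrarily small, and the Schur complement estimate does not depend on the matrix size. So $z$ is good.
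\end{proof}

\subsection*{Real rank zero}

Once stable rank one is known, what remains is linear algebra. In the next proof many norms are uncontrolled. This does no harm, since width does not see norms and the end product is an isometry.

\begin{lem}\label{lem:gauss}
Let $h$ be a self-adjoint section of bounded width, and let $\e>0$. There are sections $h'=h'^*$ and $V_\pm$ of bounded width such that $\|h-h'\|<\e$, $\pm V_\pm^*h'V_\pm\ge0$, and $V_+^*V_+$ and $V_-^*V_-$ are complementary projections modulo $\cJ$.
\end{lem}

\begin{proof}
We work on one chain, on which $h$ has width at most $r$. All bounds on sizes will depend only on $r$.

\emph{Step 1: small kernels.} Let $\Gamma_s=Q_s^\perp hQ_s$, regarded as an operator on $Q_sH$. There is a continuous $\alpha_s\colon Q_sH\to\C^r$ with $\ker\alpha_s=\ker\Gamma_s$: take a witness of the size and multiply it by $\Gamma_s^*\Gamma_s$. Both $\delta_{s+1}^*h$ and $\alpha_{s+1}$ vanish on $\ker\alpha_s$. By (S2), their restrictions to $Q_sH$ can be approximated by $C_s\alpha_s$ and $A_s\alpha_s$, with $C_s$ and $A_s$ continuous. Choose the $C_s$ first, and then $A_{N-2},\dots,A_1$ in turn, each with an accuracy depending on the earlier choices. This makes
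$$h_{ba}\approx C_{b-1}A_{b-2}\cdots A_a\alpha_a\delta_a\qquad(a<b)$$
as accurate as we please.

Replace $A_s$ by the invertible matrix $\left(\begin{smallmatrix}A_s&\eta\\ \eta&0\end{smallmatrix}\right)$, with $\eta>0$ very small, and pad $C_s$ and $\alpha_s$ by zeros. The products then factor, and we get continuous $f_b,g_a\colon X\to\C^{2r}$ with $h_{ba}\approx f_b^*g_a$ for $a<b$. Form the self-adjoint matrix with these lower entries and the diagonal of $h$, and let $h'$ be its sum with $\eta(S+S^*)$. We can arrange $\|h-h'\|<\e/2$. The off-diagonal corners of $h'$ have size at most $\rho=2r+1$.

The map $\beta_s\xi=(\xi_1,\sum_{b\le s}f_b\xi_b)\in\C^\rho$, where $f_1=0$, is injective on the kernel of $Q_sh'Q_s$ in $Q_sH$. Indeed, suppose $\xi$ is in this kernel, $\beta_s\xi=0$ and $\xi_1=\dots=\xi_a=0$ with $a<s$. Then row $a$ of the equation reads $\eta\xi_{a+1}=0$.

\emph{Step 2: elimination.} We construct continuous invertible $L_s$ and subspaces $F_s(x)\subset Q_sH$, increasing in $s$ and starting from $L_0=1$, $F_0=0$. With $h_s=L_s^*h'L_s$, they will satisfy:
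\begin{enumerate}
\item[(a)] $Q_s^\perp L_s=Q_s^\perp$, and $L_s\xi=\xi$ whenever $Q_s\xi=Q_sh'\xi=0$;
\item[(b)] $F_s$ reduces $h_s$, and $h_s^2=1$ on $F_s$;
\item[(c)] $F_s$ is the kernel of a continuous map $Q_sH\to\C^\rho$;
\item[(d)] $L_{s-1}^{-1}L_s$ and its adjoint are the identity on $F_{s-1}$.
\end{enumerate}

Given $L_{s-1}$, let $D=Q_sh_{s-1}Q_s$, acting on $Q_sH$, and let $B=Q_sh_{s-1}Q_s^\perp$. By (a), $L_{s-1}$ preserves $Q_sH$, so $\beta=\beta_sL_{s-1}$ is injective on $\ker D$. By compactness, $D^2+\beta^*\beta\ge2\delta^2$ for some $\delta\in(0,1)$. So $\beta$ is injective on the spectral subspace $\{|D|\le\delta\}$. Let $F_s$ be the spectral subspace $\{|D|\ge\delta\}$. It contains $F_{s-1}$, and it is the kernel of $\beta(\delta-|D|)_+$, which gives (c).

Put $m=\max(|D|,\delta)$ and
$$L_s=L_{s-1}\begin{pmatrix}m^{-1/2}&-Dm^{-2}B\\0&1\end{pmatrix}.$$
The first block row of $h_s$ is $\big(Dm^{-1},\ m^{-1/2}(1-D^2m^{-2})B\big)$, which gives (b). The subspace $F_{s-1}$ is invariant under $D$, and on it $m=1$ and $B^*=0$; this gives (d). If $Q_s\xi=Q_sh'\xi=0$, then $B\xi=Q_sL_{s-1}^*Q_sh'\xi=0$, which gives (a).

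Put $L=L_N$ and $\Sigma=h_N=L^*h'L$, a self-adjoint contraction. By (b) and (d), $F_s$ reduces both $\Sigma$ and $L_s^{-1}L$. By (c), the commutator of $Q_s$ with any continuous function reduced by $F_s$ has size at most $2\rho$. So all continuous functions of $\Sigma$ have width at most $2\rho$. By (a), $[L_s,Q_s]$ vanishes on the kernel of $Q_sh'Q_s^\perp$. Hence $L=L_s(L_s^{-1}L)$ has width at most $3\rho$.

\emph{Step 3: normalization.} The column
$$T=(L\Sigma_+,\ L\Sigma_-,\ 1-|\Sigma|)\colon H\to H^3$$
is injective. Write $T^*T=R^*R$, with $R$ the upper triangular Cholesky factor. Since
$$Q_sRQ_s^\perp=(Q_sR^*Q_s)^{-1}Q_sT^*TQ_s^\perp,$$
$R$ has bounded width. So do the components of the isometry $V=TR^{-1}=(V_+,V_-,V_0)$. We have
$$\pm V_\pm^*h'V_\pm=(R^{-1})^*\Sigma_\pm^3R^{-1}\ge0.$$

Let $E$ be the first coordinate projection of $H^3$. For $\xi\in F_N$ we have $(1-|\Sigma|)\xi=0$ and $ET\xi=T\Sigma_+\xi$. By (c), $V_0$ and $(1-VV^*)EV$ have size at most $\rho$. Hence, modulo $\cJ$, $V_+^*V_+=V^*EV$ is a projection with complement $V_-^*V_-$.
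\end{proof}

\begin{prop}\label{prop:rr0}
$\cA/\cJ$ has real rank zero.
\end{prop}

\begin{proof}
Take $h$ and $\e$ as in Lemma \ref{lem:gauss}, and work in $\cA/\cJ$. Put $e=V_+^*V_+$. Then $V_+^*(h+2\e)_+V_+\ge\e e$. So $e$ is equivalent to a projection $p$ in the hereditary subalgebra $B$ generated by $(h+2\e)_+$. In the same way, $1-e$ is equivalent to a projection $q$ in the hereditary subalgebra generated by $(2\e-h)_+$.

By Proposition \ref{prop:sr1} we may cancel, so $1-q\sim p$. Since $(h-2\e)_+$ is orthogonal to $q$, it is Cuntz subequivalent to $p$. Both lie in $B$, which has stable rank one. By \cite[Proposition 2.4]{rordam:uhf}, a unitary $u$ in the unitization of $B$ conjugates $(h-3\e)_+$ into $pBp$. The projection $P=u^*pu\in B$ acts as a unit on $(h-3\e)_+$ and annihilates $(h+3\e)_-$. Therefore
$$(h-3\e)_+-(h+3\e)_-+\e(2P-1)$$
is self-adjoint, invertible and within $4\e$ of $h$.
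\end{proof}

\subsection*{Putting the ideal back}

Lemma \ref{lem:HS} gives $\cA\cap\cK=\cJ$, so $\hA/\cK=\cA/\cJ$. The algebra $\cK$ is the ideal $\cJ$ of the family of one-point chains $(\{x\},N_i)$, so it is nuclear. By Proposition \ref{prop:layers}, $\hA$ is nuclear.

Suppose $T\in\hA$ is invertible modulo $\cK$. Write $T=U|T|$ pointwise, with $U$ unitary. If $T$ is self-adjoint, take $U=2\cdot1_{[0,\infty)}(T)-1$. For small $\delta>0$ the projection $E=1_{[0,\delta]}(|T|)$ has bounded rank, so $UE\in\cK$. Then $T+\delta UE\in\hA$ is invertible and within $\delta$ of $T$, and it is self-adjoint if $T$ is. By Propositions \ref{prop:sr1} and \ref{prop:rr0}, $\hA$ has stable rank one and real rank zero.

This proves Theorem \ref{thm:data}, and with it Theorem \ref{thm:main}.

\end{document}
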